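\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{hypothesis}[lemma]{Hypothesis}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\us}{u_\star}
\newcommand{\zs}{z_{\mathrm{s}}}
\newcommand{\As}{A_{\mathrm{s}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
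\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\Av}{\operatorname{Av}}

\title{\textbf{Kardar--Parisi--Zhang limits for noisy wave trains\\ and Turing patterns via normal forms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study periodic patterns in one-dimensional reaction-diffusion systems driven by persistent noise of small amplitude $\eps$. The noise is white in time and has a fixed correlation length. Assuming only diffusive spectral stability, we prove that the pattern survives for times of order $\eps^{-4}$ and that, on the length scale $\eps^{-2}$, its phase follows the Kardar--Parisi--Zhang equation with explicit coefficients. For Turing patterns the nonlinear coefficient vanishes and the limit is the Edwards--Wilkinson equation. The approximation is uniform, has an algebraic rate, and holds on large rings and on the real line. The proof constructs a stochastic normal form: a corrected Cole--Hopf variable in which the nonlinear terms up to degree four reduce to shifts of the frequency and the group velocity.
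\end{abstract}

\section{Introduction}

Reaction and diffusion suffice to organize a homogeneous medium into a periodic pattern \cite{turing}. In a large domain such a pattern is only weakly stable, because slow variations of its phase relax diffusively. Schneider \cite{schneider} proved for the Swift--Hohenberg equation that this weak relaxation still controls the nonlinear dynamics; see \cite{jz,sssu} for reaction-diffusion systems. Scheel and Wu \cite{sw} exposed the mechanism with a normal form: on a lattice of local phases, the nonlinear terms are visibly too small to affect the decay. Recent work \cite{dr,adr} allows bounded perturbations and modulations without any localization, and describes the phase by a viscous Hamilton--Jacobi equation. In all of these results the pattern is perturbed once and then left alone. A physical pattern is perturbed everywhere and at all times. One then wants to know whether it survives, and which law its phase obeys.

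We study this question for the It\^o equation
\begin{equation}\label{e:rd}
\rd u=\big(D\partial_{xx}u+f(u)\big)\rd t+\eps g(u)\,\rd W,\qquad W=\rho*B,\qquad u(t,x)\in\R^n .
\end{equation}
The eigenvalues of the matrix $D$ have positive real parts, $f:\R^n\to\R^n$ and $g:\R^n\to\R^{n\times n'}$ are smooth, $\rho\in C_c^\infty(\R)$, and $\partial_tB$ is an $\R^{n'}$-valued space-time white noise. None of these depends on $\eps$.

Physicists have long predicted the answer. Phase reduction \cite{kuramoto} and symmetry arguments \cite{gmsb} suggest that the phase of a noisy oscillating or traveling pattern solves the Kardar--Parisi--Zhang (KPZ) equation \cite{kpz}, and KPZ scaling has been measured in polariton condensates \cite{fontaine}. As far as we know, the prediction has not been proved for any reaction-diffusion system. Results on stochastic waves, such as \cite{hh,vdbh}, treat fronts and pulses, whose linearization has a spectral gap in the direction of propagation. KPZ limits are known for particle systems \cite{bg,gj,dt,yang} and for scalar interface equations \cite{hq,hx}, where a height function is part of the model from the start.

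To see the difficulty, write $u\approx\us(x-\omega_0t-h)$ for a periodic profile $\us$. In a frame moving with the group velocity, a formal expansion gives
\[
h_t=dh_{xx}+\nu h_x^2+\eps\cdot\text{noise}+\dots .
\]
The displayed terms balance for $x\sim\eps^{-2}$, $t\sim\eps^{-4}$ and $h\sim1$. However, the modulation is never slow: the noise keeps $h_x$, its derivatives and all damped modes at size $\eps$, fluctuating on the scale of one wavelength. A term of degree $l$ in these quantities can therefore contribute $\eps^{l-4}$ to the phase.
\begin{itemize}
\item[(i)] Terms of degree five and higher are negligible.
\item[(ii)] Terms of degree four contribute at order one.
\item[(iii)] Terms of degree two and three diverge unless there are cancellations.
\end{itemize}
The last class contains $h_{xx}^2$, $h_x^3$ and the interactions with damped modes, all of which are harmless in the deterministic theory. Our goal is to find a variable in which the cancellations are explicit.

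Our assumptions are those of the deterministic theory.

\begin{hypothesis}[\textbf{existence}]\label{h:1}
For some $\omega_0\in\R$, the equation $Du''+\omega_0u'+f(u)=0$ has a nonconstant $2\pi$-periodic solution $\us$.
\end{hypothesis}

Let $A=D\partial_{xx}+\omega_0\partial_x+f'(\us)$. Its Bloch operators $A(p)=\re^{-\ri px}A\re^{\ri px}$, $|p|\le\frac12$, act on $2\pi$-periodic functions.

\begin{hypothesis}[\textbf{spectral stability}]\label{h:2}
\begin{itemize}
\item[(i)] For $p\ne0$, the spectrum of $A(p)$ lies in the open left half-plane.
\item[(ii)] The same holds for $p=0$, except for an algebraically simple eigenvalue $0$.
\item[(iii)] The continuation of this eigenvalue satisfies $\Lambda(p)=\ri cp-dp^2+O(p^3)$ with $d>0$.
\end{itemize}
\end{hypothesis}

By the implicit function theorem, $\us$ belongs to a family of wave trains $\us(kx-\omega(k)t;k)$ with $\omega(1)=\omega_0$. Let $u_{\mathrm{ad}}$ span the kernel of $A(0)^*$, normalized by $\frac1{2\pi}\int_0^{2\pi}u_{\mathrm{ad}}\cdot\us'=1$, and put
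\begin{equation}\label{e:coef}
\nu=\tfrac12\omega''(1),\qquad
\gamma(\eta)=\int_\R g(\us(x))^{T}u_{\mathrm{ad}}(x)\,\rho(x-\eta)\,\rd x,\qquad
q=\frac1{2\pi}\int_0^{2\pi}|\gamma|^2 .
\end{equation}
The limit equation is
\begin{equation}\label{e:kpz}
\partial_\tau H=d\,\partial_{yy}H+\nu(\partial_yH)^2+\sqrt q\,\dot{\mathsf B},\qquad H(0,\cdot)=h_0,
\end{equation}
with a scalar space-time white noise $\dot{\mathsf B}$. We understand it in the Cole--Hopf sense. That is, with $\lambda=\nu/d$ and $\cE(h)=\int_0^h\re^{\lambda a}\rd a$, the function $\mathsf Z=\cE(H)$ solves the It\^o equation
\begin{equation}\label{e:she}
\partial_\tau\mathsf Z=d\,\partial_{yy}\mathsf Z+\sqrt q\,(1+\lambda\mathsf Z)\dot{\mathsf B}.
\end{equation}
This defines $H$ because $1+\lambda\mathsf Z$ stays strictly positive \cite{mueller}. We say that an event holds \emph{with overwhelming probability} if its complement has probability $O(\eps^j)$ for every $j$ as $\eps\to0$.

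\begin{theorem}[\textbf{KPZ limit on rings}]\label{t:1}
Assume Hypotheses \ref{h:1} and \ref{h:2}. There are $\delta>0$ and deterministic numbers
\[
\omega_\eps=\omega_0+O(\eps^2),\qquad c_\eps=\omega'(1)+O(\eps^2)
\]
with the following property. Fix $T>0$ and $M\ge5$, and let $N$ be an integer with $\eps^{-2}\le N\le\eps^{-M}$. Let $h_0$ be smooth and $2\pi N\eps^2$-periodic, with $h_0$ and each of its derivatives bounded independently of $\eps$. Let $u$ solve \eqref{e:rd} on the ring $\R/2\pi N\Z$ with $u(0,x)=\us(x-h_0(\eps^2x))$.

Then an extension of the probability space carries a solution $H$ of \eqref{e:kpz} on $\R/2\pi N\eps^2\Z$ such that, with overwhelming probability, $u$ exists up to time $T\eps^{-4}$ and
\begin{equation}\label{e:main}
\Big|u(t,x)-\us\Big(x-\omega_\eps t-H\big(\eps^4t,\eps^2(x-c_\eps t)\big)\Big)\Big|\le\eps^\delta
\end{equation}
for all $0\le t\le T\eps^{-4}$ and all $x$.
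\end{theorem}

On the line the noise is unbounded, so a global condition on the kinetics is needed to have a solution.

\begin{theorem}[\textbf{KPZ limit on the line}]\label{t:2}
Assume in addition that $f$ and $g$ are globally Lipschitz. Let $h_0$ be bounded on $\R$ together with all its derivatives, and let $u$ solve \eqref{e:rd} on $\R$ with $u(0,x)=\us(x-h_0(\eps^2x))$. For every $T>0$ and $M\ge5$ there is, on an extension of the probability space, a solution $H$ of \eqref{e:kpz} on $\R$ such that, with overwhelming probability, \eqref{e:main} holds for $0\le t\le T\eps^{-4}$ and $|x|\le\eps^{-M}$.
\end{theorem}

\begin{remark}\upshape
\begin{itemize}
\item[(i)] For a Turing pattern, $\us$ is even and $\omega_0=0$. Reflection symmetry then gives $\omega\equiv0$, so $\nu=0$ and \eqref{e:kpz} is the linear Edwards--Wilkinson equation. Thus the hypotheses of \cite{sw} imply that the linear phase equation remains correct under persistent noise, for phase excursions of order one.
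\item[(ii)] Traveling patterns typically have $\nu\neq0$. Examples are the plane waves of small nonzero wavenumber in $u_t=(1+\ri\alpha)u_{xx}+u-(1+\ri\beta)|u|^2u$ with $1+\alpha\beta>0$ and $\alpha\ne\beta$.
\item[(iii)] Take $h_0=0$ and $q>0$ on the line, and let first $\eps\to0$ and then $\tau\to\infty$. The phase of a Turing pattern has Gaussian fluctuations of order $\tau^{1/4}$. If $\nu\ne0$, the large-time theory of \eqref{e:kpz} \cite{qs,virag} gives fluctuations of order $\tau^{1/3}$ with the GOE Tracy--Widom law.
\item[(iv)] These are weak-noise results. We make no claim about $t\to\infty$ at fixed $\eps$, and we have not optimized $\delta$.
\end{itemize}
\end{remark}

The proof has three parts. The first is a change of coordinates. We use a lattice of local phases as in \cite{sw}, combined with a change of the independent variable as in \cite{dsss,jz}, so that translation symmetry remains exact for phases of any size.

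The second and main part is the construction of a variable that solves the linear equation \eqref{e:she} up to negligible errors. The Cole--Hopf transform was applied to particle systems in \cite{bg}, in approximate form in \cite{dt,yang}, and to deterministic wave trains in \cite{dr}. We correct it by adding polynomials in the fluctuations. This borrows from the perturbed test function method \cite{psv}, and from Varadhan's decomposition of an observable into a gradient and an element of the range of the generator \cite[Ch.~7]{kl}. One cubic term resists every local corrector, and we remove it with a corrector that extends over the mesoscopic length $\eps^{-3/4}$.

The third part is a bootstrap. The corrected equation reproduces the H\"older bound on the phase that was used to derive it. No invariant measure of \eqref{e:rd} is needed.

Section \ref{s:2} introduces the coordinates, and Section \ref{s:3} contains the linear estimates. The correctors are constructed in Section \ref{s:4}, and Theorem \ref{t:1} is proved in Section \ref{s:5}. The appendix contains two standard probabilistic bounds and the passage to Theorem \ref{t:2}.

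\paragraph{Notation.} We write $\partial$ for the spatial derivative, $\langle a\rangle=(1+a^2)^{1/2}$, and $\langle\cdot,\cdot\rangle$ for the $L^2$ product. Functions on the ring are viewed as periodic functions on $\R$. We abbreviate the Burkholder--Davis--Gundy inequality by BDG, and refer to \cite{walsh} for stochastic integration. The proofs are written for $n'=1$. For general $n'$, sum each expression that is quadratic in the noise coefficients over the noise components.

\section{Normal form}\label{s:2}

We work on the ring and in the frame moving with speed $\omega_0$. This adds $\omega_0\partial_xu$ to the drift in \eqref{e:rd}, makes $\us$ stationary, and leaves the law of the noise unchanged. The solution exists and is smooth in $x$ up to a possible blow-up time.

Choose $\zeta\in C_c^\infty((-1,1),\R^n)$ with $\langle\us',\zeta\rangle=1$. Choose $b\in C_c^\infty(\R)$ with $b\geq0$, $b=1$ on $[-1,1]$, and $\sum_jb(\cdot-2\pi j)=1$. Let $\zeta_j$ and $b_j$ be their translates by $2\pi j$. We define local phases $\theta_j(t)$, continuously in $t$, by
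\begin{equation}\label{e:theta}
\langle u(t,\cdot+\theta_j)-\us,\zeta_j\rangle=0,
\end{equation}
and set
\[
\psi=\sum_j\theta_jb_j,\qquad v(t,\xi)=u(t,\xi+\psi(t,\xi))-\us(\xi),\qquad z=v-\psi\us',\qquad V=(\psi',v).
\]
Initially $\theta_j=h_0(2\pi j\eps^2)+O(\eps^2)$, and $V=O(\eps^2)$ in every $C^m$. The derivative of \eqref{e:theta} in $\theta_j$ is $1+\langle v',\zeta_j\rangle$. Hence the coordinates persist as long as $\|V\|_{C^1}<\delta_\star$, for a small constant $\delta_\star$.

Since $\theta_j=-\langle z,\zeta_j\rangle$, the pair $V$ is a linear function of $z$ with finite range. This function vanishes on $z=\us'$.

\begin{lemma}[\textbf{normal form coordinates}]\label{l:nf}
There is a cylindrical Wiener process $\tB$ such that, while $\|V\|_{C^1}<\delta_\star$,
\begin{equation}\label{e:z}
\rd z=(Az+\cN)\,\rd t+\eps\int\cR_\eta\,\rd\tB(\eta).
\end{equation}
The coefficients $\cN(\xi)$ and $\cR_\eta(\xi)$ depend smoothly on $V$ and its first two derivatives within a fixed distance of $\xi$. They commute with translations by $2\pi$. Moreover:
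\begin{itemize}
\item[(i)] $\cN=\cN^0(V)+\eps^2\cN^1(V)$, and $\cN^0$ vanishes to second order at $V=0$;
\item[(ii)] $\cR_\eta$ is supported within a fixed distance of $\eta$, and equals $\cR^0_\eta=g(\us)\rho(\cdot-\eta)$ at $V=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $U=\us+v$ and $\nabla=(1+\psi')^{-1}\partial$. The map $\varphi\mapsto(1+\psi')^{1/2}\varphi(\cdot+\psi)$ is unitary on $L^2$ of the ring and predictable. It therefore transforms $B$ into another cylindrical Wiener process $\tB$. (We freeze $\psi$ if the coordinates cease to exist.) At the point $x=\xi+\psi(\xi)$, the noise in \eqref{e:rd} is $\eps\int\cQ_\eta(\xi)\,\rd\tB(\eta)$, where
\[
\cQ_\eta(\xi)=g(U(\xi))\,\rho\big(\xi-\eta+\psi(\xi)-\psi(\eta)\big)\sqrt{1+\psi'(\eta)} .
\]
Each $\theta_j$ is locally a $C^2$ function of $u$, so $\rd\theta_j=\beta_j\rd t+\eps\int\mu_{j,\eta}\rd\tB(\eta)$. Put $\beta=\sum\beta_jb_j$ and $\mu_\eta=\sum\mu_{j,\eta}b_j$. The It\^o--Wentzell formula gives
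\begin{align*}
\rd U&=(\mathcal F+\beta\nabla U)\,\rd t+\eps\int(\cQ_\eta+\mu_\eta\nabla U)\,\rd\tB(\eta),\\
\mathcal F&=D\nabla^2U+\omega_0\nabla U+f(U)+\eps^2\int\big(\tfrac12\mu_\eta^2\nabla^2U+\mu_\eta\nabla\cQ_\eta\big)\rd\eta .
\end{align*}
The constraints $\langle\rd U,\zeta_j\rangle=0$ determine
\[
\mu_{j,\eta}=-\frac{\langle\cQ_\eta,\zeta_j\rangle}{\langle U',\zeta_j\rangle},\qquad
\beta_j=-\frac{\langle\mathcal F,\zeta_j\rangle}{\langle U',\zeta_j\rangle}.
\]
Since $\rd z=\rd U-\us'\rd\psi$, we obtain \eqref{e:z} with
\[
\cN=\mathcal F-Az+\beta(\nabla U-\us'),\qquad\cR_\eta=\cQ_\eta+\mu_\eta(\nabla U-\us').
\]
At $\eps=0$ the function $\mathcal F$ vanishes for $V=0$, and its linearization is
\[
Av-2D\psi'\us''-D\psi''\us'-\omega_0\psi'\us'=Av-A(\psi\us')=Az .
\]
The phase $\psi$ enters all of these formulas only through $\psi'$. The assertions follow.
\end{proof}

\section{Linear Fourier-Bloch estimates}\label{s:3}

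We now separate a scalar phase from exponentially damped modes, and identify the quadratic coefficient of the phase equation.

\subsection{Neutral and damped modes}

For small $p$, let $e(p)$ and $e^*(p)$ be the eigenfunctions of $A(p)$ and $A(p)^*$ that belong to $\Lambda(p)$. We take them smooth in $p$, conjugated by $p\mapsto-p$, and such that $e(0)=\us'$, $e^*(0)=u_{\mathrm{ad}}$, and $e\cdot\overline{e^*}$ has mean one. Let $\pi(p)$ be the spectral projection.

Fix a small $p_0\le1/24$. Let $\chi\geq0$ be an even cutoff, equal to one on $[-p_0/2,p_0/2]$ and supported in $[-p_0,p_0]$, and put $\chi_1=\chi(\cdot/2)$. Define
\begin{align*}
(\Phi z)(\xi)&=-\frac1{2\pi}\iint\chi(p)\,\re^{\ri p(\xi-x)}\,z(x)\cdot\overline{e^*(p,x)}\,\rd p\,\rd x,\\
(E\phi)(\xi)&=-\frac1{2\pi}\iint\chi_1(p)\,\re^{\ri p(\xi-x)}\,e(p,\xi)\,\phi(x)\,\rd p\,\rd x .
\end{align*}
Both operators have smooth, rapidly decaying kernels. We have $\Phi\us'=-1$ and $E1=-\us'$, and $E\Phi$ has Bloch symbol $\chi(p)\pi(p)$.

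By cutting off the cubic remainder outside $[-2p_0,2p_0]$, we extend $\Lambda$ to a Fourier multiplier on $\R$ of the form
\[
\Lambda=c\partial+\partial^2\Lambda_2,\qquad\Lambda_2(\cdot)-d\in C_c^\infty,\quad\Lambda_2(0)=d,\quad\operatorname{Re}\Lambda_2\ge d/2 .
\]
Let $\As$ be the operator with Bloch symbol $A(p)-\chi(2p)\pi(p)$. Then $\Phi A=\Lambda\Phi$ and $(1-E\Phi)A=\As(1-E\Phi)$. Our variables are
\[
\phi=\Phi z,\qquad w=\partial\phi,\qquad\zs=z-E\Phi z,\qquad X=(w,\zs)=:\cL z .
\]
With $\cA=\operatorname{diag}(\Lambda,\As)$, they satisfy
\begin{equation}\label{e:X}
\rd\phi=(\Lambda\phi+\Phi\cN)\rd t+\eps\!\int\!\Phi\cR_\eta\,\rd\tB,\qquad
\rd X=(\cA X+\cL\cN)\rd t+\eps\!\int\!\cL\cR_\eta\,\rd\tB .
\end{equation}
The spectrum of $w$ lies in $[-p_0,p_0]$.

To keep track of locality we use the seminorms
\[
|X|_{m,\alpha,\xi}=\sup_{a\in\R}\langle a\rangle^{-\alpha}\sum_{j\le m}|\partial^jX(\xi+a)| .
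\]
An $l$-linear map $F$ between smooth bounded functions is \emph{quasi-local} if it commutes with translation by $2\pi$ and, for every $j$, there is $m$ such that for all $\alpha$
\begin{equation}\label{e:ql}
|\partial^jF(X_1,\dots,X_l)(\xi)|\le C_{j,\alpha}\prod_{i=1}^l|X_i|_{m,\alpha,\xi}.
\end{equation}
For $l=0$ this means a smooth $2\pi$-periodic function. The class is closed under products, derivatives, compositions, and convolution with rapidly decaying integrable kernels.

Both $V$ and $\psi-\phi$ are quasi-local linear functions of $X$. Indeed, substitute $z=E\phi+\zs$. Constants in $\phi$ do not contribute, so at the point $\xi$ we may replace $\phi$ by $\int_\xi^{\,\cdot}w$. In the same way, $X$ is a quasi-local function of $V$.

Let $P_s=\re^{s(\Lambda-c\partial)}$ and $P^\circ_s=\re^{sd\partial^2}$. We use the same symbols for their kernels.

\begin{lemma}[\textbf{linear estimates}]\label{l:lin}
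There is $\gamma_0>0$ such that the following hold for all $m$ and $\alpha$.
\begin{itemize}
\item[(i)] $|\re^{s\As}z|_{m,\alpha,\xi}\le C\re^{-\gamma_0s}|z|_{m,\alpha,\xi}$ and $|\re^{s\Lambda}w|_{m,\alpha,\xi}\le C(1+s)^\alpha|w|_{m,\alpha,\xi}$.
\item[(ii)] For $j\le2$, the norm of $\partial^jP_s$ on $L^\infty$ is at most $Cs^{-j/2}$. For every $j$, the kernel of $\partial^jP_s\chi_1$ is bounded by $C(1+s)^{-(j+1)/2}\langle a/\sqrt{1+s}\rangle^{-\alpha}$.
\item[(iii)] The periodized kernels on the ring satisfy $\|P_s\|_2^2+\|P_s^\circ\|_2^2\le Cs^{-1/2}$ for $s\le T\eps^{-4}$, and
\[
\int_0^\infty\|P_s(\cdot+a)-P_s\|_2^2\,\rd s\le C|a|,\qquad\int_0^\infty\|P_s-P_s^\circ\|_2^2\,\rd s\le C .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The Bloch operators of $\As$ are uniformly sectorial and smooth in $p$. By Hypothesis \ref{h:2} and compactness, their spectra lie in $\{\operatorname{Re}<-2\gamma_0\}$ for some $\gamma_0>0$. Their semigroups, and all $p$-derivatives of them, are therefore $O(\re^{-\gamma_0s})$. Inverting the Bloch transform, we find that $\re^{s\As}$ maps $L^2$ of one period cell to $L^2$ of a cell $j$ periods away with norm at most $C_\alpha\re^{-\gamma_0s}\langle j\rangle^{-\alpha}$. Parabolic estimates over one unit of time give the first bound in (i).

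For $s\ge1$ the rescaled symbols $\exp(-p^2\Lambda_2(p/\sqrt s))$ are bounded in Schwartz space. For $s\le1$, $P_s$ is $P^\circ_s$ composed with the identity plus a Schwartz convolution. This gives (ii) and the second bound in (i).

Part (iii) follows from Parseval's identity and $N\ge\eps^{-2}$. The symbol of $P_s$ is bounded by $\re^{-dp^2s/2}$. The symbol of $P_s-P^\circ_s$ has compact support and is bounded by $Cs|p|^3\re^{-dp^2s/2}$.
\end{proof}

\subsection{The quadratic coefficient}

Let $X_0=(1,0)$. Let $\cN^{(2)}(X,X)$ be the quadratic Taylor term of $\cN^0$, regarded as a function of $X$.

\begin{lemma}[\textbf{dispersion relation}]\label{l:nu}
We have $c=\omega_0-\omega'(1)$ and $\Phi\cN^{(2)}(X_0,X_0)=\nu$.
\end{lemma}

\begin{proof}
Set $\eps=0$ and insert the wave train with wavenumber $k=(1+w_0)^{-1}$, on the line. Then $\theta_j=2\pi jw_0+\Omega t+\mathrm{const}$, where
\[
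\Omega=\omega(k)/k-\omega_0=(\omega_0-\omega'(1))w_0+\nu w_0^2+O(w_0^3).
\]
The pair $V$ is $2\pi$-periodic, independent of $t$, and $O(w_0)$. Hence $\partial_t\phi=\Omega$ and $\phi(\xi+2\pi)=\phi(\xi)+2\pi w_0$. The function $w$ is $2\pi$-periodic with spectrum in $[-p_0,p_0]$, so $w\equiv w_0$. The equation $\As\zs=-(1-E\Phi)\cN$ gives $\zs=O(w_0^2)$. The $\phi$-equation in \eqref{e:X} now reads $\Omega=cw_0+w_0^2\,\Phi\cN^{(2)}(X_0,X_0)+O(w_0^3)$.
\end{proof}

\section{Nonlinear terms and correctors}\label{s:4}

In this section we assume a priori bounds on the solution and use them to construct the corrected Cole--Hopf variable. The bounds are recovered in Section \ref{s:5}.

\subsection{A priori bounds and polynomial functionals}

Put
\[
h=\phi-C_\eps t,\qquad Y=\re^{\lambda h}.
\]
The deterministic constant $C_\eps=O(\eps^2)$ is defined in \eqref{e:Ceps} by a formula that does not involve the solution or $N$.

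Fix a small $\kappa>0$. Let $m_*=\lceil\kappa^{-2}\rceil$ and $K=\kappa\log(1/\eps)/(10+10|\lambda|)$. The constant $K_*$ below is chosen in Section \ref{s:5}. Let $t_*$ be the minimum of $T\eps^{-4}$ and the first time at which one of the following fails:
\begin{itemize}
\item[(a)] $\|h\|_\infty<K$;
\item[(b)] $\sup_{r\ge1}r^{-1/2}\|\phi(\cdot+r)-\phi\|_\infty<\eps^{1-\kappa}$;
\item[(c)] $\|\zs\|_\infty<\eps^{1-\kappa}$;
\item[(d)] $\|V\|_{C^1}<\delta_\star$ and $\|u\|_{C^{m_*}}<K_*$.
\end{itemize}

We write $a_1\prec a_2$ if $|a_1|\le C'\eps^{-C\kappa}a_2$ for all $t\le t_*$. Here $C$ is independent of $\kappa$, $T$ and $M$, and $C'$ is independent of $\eps$ and $N$. Logarithms of $\eps$ are absorbed in this notation.

By (a), $Y^{\pm1}\le\eps^{-\kappa/10}$. By (d), $\zs$ is bounded in $C^{m_*}$. Interpolating with (c) gives $\|\zs\|_{C^m}\le C\eps^{1-2\kappa}$ for $m\le1/\kappa$. The argument below uses only a fixed finite number of derivatives, and we take $1/\kappa$ larger than this number. Next,
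\[
\partial^jP_sw(\xi)=\int(\partial^{j+1}P_s\chi_1)(a)\,\big(\phi(\xi-a)-\phi(\xi)\big)\,\rd a .
\]
So (b) and Lemma \ref{l:lin} give, for all $s\ge0$,
\begin{equation}\label{e:apr}
\partial^jP_sw\prec\eps(1+s)^{-1/4-j/2},\qquad\|\re^{s\cA}X\|_{C^m}\prec\eps(1+s)^{-1/4}.
\end{equation}

Let $\cP_l$ be the class of scalar functionals $\sum_i\eps^{2i}F_i(X,\dots,X)$, where $F_i$ is quasi-local and $(l-2i)$-linear. Elements of $\cP_l$ and their derivatives are $\prec\eps^l$. By Lemma \ref{l:nf} and Taylor's formula, the components of $\cN$ lie in $\cP_2+\cP_3+\cP_4$, up to a remainder $\prec\eps^5$. The coefficient $\cR_\eta$ has a similar expansion that starts with $\cR^0_\eta$.

For $F\in\cP_l$, It\^o's formula gives $\rd F=\cG F\,\rd t+\eps\int F'[\cL\cR_\eta]\,\rd\tB$. The generator and its leading part are
\begin{align*}
\cG F&=F'[\cA X+\cL\cN]+\frac{\eps^2}2\int F''[\cL\cR_\eta,\cL\cR_\eta]\,\rd\eta,\\
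\cG_0F&=F'[\cA X]+\frac{\eps^2}2\int F''[\cL\cR^0_\eta,\cL\cR^0_\eta]\,\rd\eta .
\end{align*}
Here $\cG_0F\in\cP_l$, and $(\cG-\cG_0)F\in\cP_{l+1}+\dots+\cP_4$ up to a remainder $\prec\eps^5$.

In these formulas we integrate over $\eta\in\R$. On the ring, $\cR_\eta$ is periodized, which produces cross terms between $\eta$ and $\eta+2\pi Nj$, $j\neq0$. All functionals to which we apply the formulas decay faster than any power beyond distance $\eps^{-1}\ll N$. The cross terms are therefore smaller than any power of $\eps$, and we absorb them in the remainders.

\subsection{Averaging}

Using an auxiliary noise $B'$ on the line, let
\[
\Xi_s=\int_0^s\!\!\int\re^{s'\cA}\cL\cR^0_\eta\,\rd B'(s',\eta).
\]
The $w$-component of $\cL$ contains a derivative. By Lemma \ref{l:lin}, the limit $\Xi_\infty$ therefore exists, and all moments of $\Xi_\infty-\Xi_s$ and its derivatives at a point are $O((1+s)^{-1/4})$ in norm. For $F\in\cP_l$ put
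\[
Q_sF(X)=\EE F(\re^{s\cA}X+\eps\Xi_s),\qquad\overline F=\frac1{2\pi}\int_0^{2\pi}\EE F(\eps\Xi_\infty)(\xi)\,\rd\xi .
\]
Then $\partial_sQ_sF=\cG_0Q_sF$, and $\overline F$ is a constant multiple of $\eps^l$. Let $\|F\|$ be the sum of the best constants in \eqref{e:ql} for the parts $F_i$, with $j=0$, $\alpha=2$ and a fixed $m$.

Let $\Pi_\ell$ be convolution with $\ell^{-1}\varpi(\cdot/\ell)$, where $\varpi\in C_c^\infty$ has integral one. Then
\begin{equation}\label{e:J}
1-\Pi_\ell=\partial\cJ_\ell,
\end{equation}
where $\cJ_\ell$ is convolution with a kernel of $L^1$ norm $C\ell$.

\begin{lemma}[\textbf{averaging}]\label{l:av}
Let $F\in\cP_l$ with $l\le4$, and let $1\le\ell\le\eps^{-1/2}$. With overwhelming probability,
\[
\Pi_\ell F(X(t))-\overline F\prec\|F\|\,\eps^l\ell^{-1/80}\qquad\text{for }\ell\le t\le t_* .
\]
\end{lemma}

\begin{proof}
Let $\|F\|=1$ and $S=\ell^{1/20}$. By Lemma \ref{l:lin}(i), $\|Q_sF\|\le C(1+s)^8$. Apply It\^o's formula to $s\mapsto\Pi_\ell Q_{t-s}F(X(s))$ on $[t-S,t]$. This writes $\Pi_\ell F(X(t))$ as the sum of three terms.

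The first is the integral of $\Pi_\ell(\cG-\cG_0)Q_{t-s}F$. It is $\prec S^9\eps^{l+1}\le\eps^l\ell^{-1}$.

The second is a stochastic integral with integrand $\eps\Pi_\ell(Q_{t-s}F)'[\cL\cR_\eta]$. Before averaging, this integrand is $\prec S^8\eps^l\langle\xi-\eta\rangle^{-2}$. After averaging, its squared $L^2(\rd\eta)$ norm is $\prec S^{16}\eps^{2l}/\ell$. The quadratic variation is thus $\prec\eps^{2l}\ell^{-3/20}$. By BDG and Lemma \ref{l:max}, the integral is $\prec\eps^l\ell^{-3/40}$, uniformly in $(t,\xi)$ and with overwhelming probability.

The third is $\Pi_\ell Q_SF(X(t-S))$. By multilinearity, each term of $Q_SF(X)-\EE F(\eps\Xi_\infty)$ contains a factor $\re^{S\cA}X$ or $\eps(\Xi_\infty-\Xi_S)$. By \eqref{e:apr}, this difference is $\prec\eps^lS^{-1/4}$. Finally, $\EE F(\eps\Xi_\infty)$ is $2\pi$-periodic, so applying $\Pi_\ell$ to it gives $\overline F+O(\eps^l/\ell)$.
\end{proof}

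This gain suffices for terms of degree four. Degrees two and three require exact cancellations.

\subsection{Homological equations}

We call a multilinear Fourier multiplier \emph{smooth} if its symbol lies in $C_c^\infty$. Such a map is quasi-local and commutes with all translations.

\begin{lemma}[\textbf{homological equations}]\label{l:hom}
The following identities hold for all $X$ on the ring whose $w$-component has spectrum in $[-p_0,p_0]$. The right-hand sides do not depend on $N$.
\begin{itemize}
\item[(i)] Let $F\in\cP_2$, and suppose that its quadratic part has mean zero at $X_0$. Then
\[
F=a\eps^2+\cG_0R+\partial S,\qquad a\in\R,\quad R,S\in\cP_2 .
\]
\item[(ii)] Let $F\in\cP_3$. Then, for a smooth symmetric trilinear multiplier $\cT$,
\[
F=\cT(w,w,w)+a\eps^2w+\cG_0R+\partial S,\qquad a\in\R,\quad R,S\in\cP_3 .
\]
If $F$ is $\eps^2$ times a linear functional, then $\cT=0$.
\end{itemize}
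\end{lemma}

\begin{proof}
We treat the part of highest degree in $X$ first. The second-order term in $\cG_0R$ has lower degree, and we add it to the terms that remain to be treated.

\emph{Terms containing $\zs$.} For such a term $F$, let $R=-\int_0^\infty F(\re^{s\cA}X)\,\rd s$. By Lemma \ref{l:lin}(i), the integral converges in all the bounds \eqref{e:ql}. It satisfies $R'[\cA X]=F$.

\emph{Terms containing only $w$.} We may replace each argument $w$ by $\chi_1w$. Let $\chi_2$ be a cutoff, equal to one on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$. The operator $\partial^{-1}(1-\chi_2)$ has a rapidly decaying integrable kernel. So $(1-\chi_2)F$ has the form $\partial S$.

On exponentials, $F(\re^{\ri p_1\xi},\dots,\re^{\ri p_l\xi})$ equals $\re^{\ri(p_1+\dots+p_l)\xi}$ times a function that is $2\pi$-periodic in $\xi$ and, by \eqref{e:ql}, smooth in $(p_1,\dots,p_l)$. Since $|p_1+\dots+p_l|\le6p_0\le\frac14$, the filter $\chi_2$ retains exactly the mean of this function. Hence $\chi_2F$ is a smooth multiplier, whose symbol $\widehat F$ we may take symmetric.

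For $l=3$ this multiplier is $\cT$. For $l=0$ it is a constant. For $l=1$, the function $\widehat F(p)-\widehat F(0)\chi_1(p)$ is divisible by $\ri p$, which gives $aw+\partial S$.

For $l=2$, the assumption in (i) says that $\widehat F(0,0)=0$. The even function $\widehat F(p,-p)$ then vanishes to second order at $p=0$. Therefore
\[
r(p)=\frac{\widehat F(p,-p)}{\Lambda(p)+\Lambda(-p)}=-\frac{\widehat F(p,-p)}{2p^2\operatorname{Re}\Lambda_2(p)}
\]
belongs to $C_c^\infty$. Let $R$ have symbol $\widehat R=r(\frac{p_1-p_2}2)\chi(p_1+p_2)$. The symbol of $F-R'[\cA X]$ is $\widehat F-(\Lambda(p_1)+\Lambda(p_2))\widehat R$. It vanishes on $p_1+p_2=0$, so it is $\ri(p_1+p_2)$ times a function in $C_c^\infty$. This is the symbol of a term $\partial S$.
\end{proof}

\subsection{The corrected Cole--Hopf variable}

\begin{proposition}[\textbf{stochastic normal form}]\label{p:nf}
There are constants $a_1\in\R$, $C_\eps=O(\eps^2)$ and $\delta_1\in(0,\frac18]$, independent of $\kappa$ and $N$, and a functional $R$ with $\|R\|_{C^2}\prec\eps^2$, such that $Z=\cE(h)+YR$ satisfies, for $t\le t_*$,
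\begin{equation}\label{e:Z}
\rd Z=\big(\Lambda Z+a_1\eps^2\partial Z+r_0+\partial r_1+\partial^2r_2\big)\rd t+\eps Y\int\cS_\eta\,\rd\tB(\eta).
\end{equation}
The errors and the noise coefficient have the following properties.
\begin{itemize}
\item[(i)] For $t<\eps^{-1/2}$ we have $r_0\prec\eps^2$ and $r_1=r_2=0$. For all $t\le t_*$, the norms in \eqref{e:err} are $\prec1$. With overwhelming probability, for $\eps^{-1/2}\le t\le t_*$,
\begin{equation}\label{e:err}
\|r_0\|_\infty\prec\eps^{4+\delta_1},\qquad\|r_1\|_\infty\prec\eps^{2+\delta_1},\qquad\|r_2\|_{C^1}\prec\eps^{1+\delta_1}.
\end{equation}
\item[(ii)] The integral operator with kernel $\cS_\eta(\xi)-\Phi\cR^0_\eta(\xi)$ has norm $\prec\eps$ on $L^2$ of the ring.
\end{itemize}
\end{proposition}

\begin{proof}
For a process $Z$, let $\cD Z$ be its drift minus $\Lambda Z$. We write $\equiv$ for equality up to terms $r_0+\partial r_1+\partial^2r_2$ that obey \eqref{e:err}. We will use repeatedly that
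\begin{equation}\label{e:parts}
Y\partial S=\partial(YS)-\lambda YwS .
\end{equation}
Until $C_\eps$ is defined, we use only that $C_\eps=a_0\eps^2+O(\eps^3)$, with $a_0$ as in Step 2.

\medskip\noindent\textbf{Step 1: the Cole--Hopf transform.}
The drifts of $\cE(h)$ and $Y$ are $Y\Upsilon$ and $\lambda Y\Upsilon$, where
\begin{equation}\label{e:Ups}
\Upsilon=cw+\partial\Lambda_2w+\Phi\cN-C_\eps+\tfrac12\lambda\eps^2\int(\Phi\cR_\eta)^2\rd\eta .
\end{equation}
On the other hand,
\[
\Lambda\cE(h)=cYw+\Lambda_2\big(Y(\partial w+\lambda w^2)\big).
\]
In the convolution with $\Lambda_2$, write $Y(\xi-a)=Y(\xi)\exp(-\lambda\int_{\xi-a}^\xi w)$ and expand the exponential. By (a), the exponential is at most $\eps^{-\kappa}$, and the kernel absorbs all powers of $a$. The terms of degree one cancel against those in \eqref{e:Ups}, and we obtain
\[
\cD\cE(h)\equiv Y(F_2+F_3+F_4-C_\eps),\qquad F_l\in\cP_l .
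\]
By Lemma \ref{l:nu}, the quadratic part of $F_2$ equals $\nu-\lambda d=0$ at $X_0$.

\medskip\noindent\textbf{Step 2: local correctors.}
For any polynomial $R$, the product rule shows that the drift of $YR$ is
\begin{equation}\label{e:prod}
Y\Big(\cG R+\lambda\Upsilon R+\lambda\eps^2\int\Phi\cR_\eta\;R'[\cL\cR_\eta]\,\rd\eta\Big).
\end{equation}
If $R\in\cP_l$ with $l\in\{2,3\}$, then $\partial^2\Lambda_2(YR)\equiv0$. Hence
\[
\cD(YR)\equiv Y(\cG_0R+\widetilde F)-c\,\partial(YR),\qquad\widetilde F\in\cP_{l+1}+\dots+\cP_4 .
\]
By Lemma \ref{l:hom}(i), $F_2=a_0\eps^2-\cG_0R_2+\partial S_2$. We add $YR_2$ to $\cE(h)$ and use \eqref{e:parts}. This changes $F_3$ and $F_4$, and leaves only $a_0\eps^2Y+\partial(YG_2)$ at degree two, where $G_2=S_2-cR_2$.

Next we apply Lemma \ref{l:hom}(ii) to the new $F_3$ and add the corresponding corrector $YR_3$. Derivatives of terms of degree three are errors of type $r_1$. The result is
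\begin{equation}\label{e:loc}
\cD\big(\cE(h)+YR_2+YR_3\big)\equiv Y\big(a_0\eps^2-C_\eps+a\eps^2w+\cT(w,w,w)+G_4\big)+\partial(YG_2),
\end{equation}
with $a\in\R$ and $G_4\in\cP_4$.

\medskip\noindent\textbf{Step 3: the cubic term.}
Let $\sigma_\eta=\partial\Phi\cR_\eta$ and $\sigma^0_\eta=\partial\Phi\cR^0_\eta$. By Lemma \ref{l:lin}(ii),
\begin{equation}\label{e:sig}
|P_s\sigma_\eta(\xi)|\le C_\alpha(1+s)^{-1}\big\langle(\xi-\eta)/\sqrt{1+s}\big\rangle^{-\alpha}.
\end{equation}
The same bound holds for $\sigma^0_\eta$, and for $\sigma_\eta-\sigma^0_\eta$ with an additional factor $\prec\eps$. With $w_s=P_sw$, define
\[
L_s=3\int_s^\infty\!\!\int\cT(P_{s'}\sigma^0_\eta,P_{s'}\sigma^0_\eta,\,\cdot\,)\,\rd\eta\,\rd s',\qquad
\cC_s=\cT(w_s,w_s,w_s)-\eps^2L_sw_s .
\]
The covariance $\int P_{s'}\sigma^0_\eta(\xi)P_{s'}\sigma^0_\eta(\xi')\,\rd\eta$ is invariant under joint translations by $2\pi$, and its spectrum lies in $[-p_0,p_0]^2$. It therefore depends only on $\xi-\xi'$. By \eqref{e:sig}, it is $O((1+s')^{-3/2})$. So $L_s$ is a convolution with a rapidly decaying kernel of size $(1+s)^{-1/2}$. Together with \eqref{e:apr}, this gives
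\begin{equation}\label{e:Cs}
\cC_s\prec\eps^3(1+s)^{-3/4},\qquad\partial\cC_s\prec\eps^3(1+s)^{-5/4}.
\end{equation}
Since $\cC_s$ commutes with all translations, we have $c\,\partial\cC_s=\cC_s'[c\,\partial w]$. The term $-\eps^2(\partial_sL_s)w_s$ equals the second-order term of $\cG_0\cC_s$. Consequently
\begin{equation}\label{e:back}
(\cG_0-c\partial)\cC_s=\partial_s\cC_s .
\end{equation}
Applying the last statement of Lemma \ref{l:hom}(ii) to $\eps^2L_0w$, we may replace $\cT(w,w,w)$ by $\cC_0$ in \eqref{e:loc}, after changing $a$, $R_3$ and $G_4$.

The last corrector is
\[
R_*=\int_0^{s_1}\cC_s\,\rd s,\qquad s_1=\eps^{-3/2}.
\]
By \eqref{e:Cs} and \eqref{e:back},
\[
\|R_*\|_{C^2}\prec\eps^{21/8},\qquad(\cG_0-c\partial)R_*=\cC_{s_1}-\cC_0,\qquad\cC_{s_1}\prec\eps^{4+1/8}.
\]
We now evaluate \eqref{e:prod} for $R_*$, using three observations.
\begin{itemize}
\item We have $\Upsilon-cw-\partial\Lambda_2w\prec\eps^2$, and $\eps^2R_*\prec\eps^{37/8}$.
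\item We have $cY\partial R_*+\lambda cYwR_*=c\,\partial(YR_*)\equiv\Lambda(YR_*)$.
\item By \eqref{e:parts}, $YR_*\partial\Lambda_2w\equiv-Y(\Lambda_2w)\,\partial R_*$.
\end{itemize}
It follows that
\begin{equation}\label{e:cub}
\cD(YR_*)\equiv-Y\cC_0+Y\int_0^{s_1}\cH_s\,\rd s,
\end{equation}
where
\begin{align*}
\cH_s={}&\cC_s'[\partial\Phi\cN]+\frac{\eps^2}2\int\big(\cC_s''[\sigma_\eta,\sigma_\eta]-\cC_s''[\sigma^0_\eta,\sigma^0_\eta]\big)\rd\eta\\
&+\lambda\eps^2\int\Phi\cR_\eta\;\cC_s'[\sigma_\eta]\,\rd\eta-\lambda(\Lambda_2w)\,\partial\cC_s .
\end{align*}
The derivatives of $\cC_s$ are
\[
\cC_s'[\varphi]=3\cT(P_s\varphi,w_s,w_s)-\eps^2L_sP_s\varphi,\qquad\cC_s''[\varphi,\varphi]=6\cT(P_s\varphi,P_s\varphi,w_s).
\]
By \eqref{e:apr}, \eqref{e:sig} and \eqref{e:Cs}, the last three terms of $\cH_s$ are $\prec\eps^4(1+s)^{-7/4}$, $\eps^4(1+s)^{-3/2}$ and $\eps^4(1+s)^{-5/4}$, respectively. The first term satisfies
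\begin{equation}\label{e:first}
\cC_s'[\partial\Phi\cN]\prec\eps^2(1+s)^{-1/2}\|\partial P_s\Phi\cN\|_\infty\prec\eps^4(1+s)^{-1}.
\end{equation}
This bound just fails to be integrable in $s$, and we improve it by averaging.

\medskip\noindent\textbf{Step 4: degree four.}
Let $s_0=\eps^{-\vartheta}$, with $\vartheta>0$ small. Let $N_2$ be the part of $\Phi\cN$ in $\cP_2$, and let $\ell=s_0^{1/4}$. By \eqref{e:J} and Lemma \ref{l:av}, for $s\ge s_0$ and with overwhelming probability,
\[
\partial P_sN_2=\partial P_s(\Pi_\ell N_2-\overline{N_2})+\partial^2P_s\cJ_\ell N_2\prec\eps^2s^{-1/2}\big(s_0^{-1/320}+s_0^{-1/4}\big).
\]
Since $\Phi\cN-N_2\prec\eps^3$, inserting this in \eqref{e:first} gives
\[
\int_{s_0}^{s_1}\cH_s\,\rd s\prec\eps^{4+\vartheta/320}.
\]

For $s\le s_0$ we use Taylor's formula. It writes $\cH_s$ as a functional $\cH_s^{(4)}\in\cP_4$ plus a remainder $\prec\eps^5$. By Lemma \ref{l:lin}, $\|\cH^{(4)}_s\|\le C(1+s)^{C_1}$ for some fixed $C_1$. Choose $\vartheta=1/(320(C_1+1))$, and put
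\begin{equation}\label{e:Ceps}
G_*=G_4+\int_0^{s_0}\cH^{(4)}_s\,\rd s,\qquad C_\eps=a_0\eps^2+\overline{G_*}.
\end{equation}
Then $\|G_*\|\le C\eps^{-1/320}$, so $\overline{G_*}=O(\eps^3)$, as assumed above. With $R=R_2+R_3+R_*$, the sum of \eqref{e:loc} and \eqref{e:cub} becomes
\[
\cD Z\equiv Y(G_*-\overline{G_*})+a\eps^2Yw+\partial(Y\overline{G_2})+\partial\big(Y(G_2-\overline{G_2})\big).
\]
Now take $\ell=\eps^{-1/2}$. For $G=G_*-\overline{G_*}$ and for $G=G_2-\overline{G_2}$, we use the identity
\[
YG=Y\Pi_\ell G-\lambda Yw\,\cJ_\ell G+\partial(Y\cJ_\ell G).
\]
In the first case, Lemma \ref{l:av} shows that the first two terms are $\prec\eps^{4+1/320}$, and $Y\cJ_\ell G\prec\eps^3$. In the second case, the first two terms are $\prec\eps^{2+1/160}$, and $\|Y\cJ_\ell G\|_{C^1}\prec\eps^{3/2}$. Hence both $Y(G_*-\overline{G_*})$ and $\partial(Y(G_2-\overline{G_2}))$ are $\equiv0$.

The two remaining terms equal
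\[
(a\eps^2+\lambda\overline{G_2})\,\partial\cE(h)=:a_1\eps^2\partial\cE(h)\equiv a_1\eps^2\partial Z .
\]
This proves \eqref{e:err} with $\delta_1=\vartheta/320$. Without Lemma \ref{l:av}, the same computations show that the errors are $\prec1$ and that $\cD Z-a_1\eps^2\partial Z\prec\eps^2$. We use the latter bound for $t<\eps^{-1/2}$. This proves (i).

\medskip\noindent\textbf{Step 5: the noise.}
The product rule gives $\cS_\eta=(1+\lambda R)\Phi\cR_\eta+R'[\cL\cR_\eta]$. Apart from the term $R_*'[\sigma_\eta]$, the difference $\cS_\eta-\Phi\cR^0_\eta$ is $\prec\eps\langle\xi-\eta\rangle^{-2}$. By \eqref{e:apr} and \eqref{e:sig}, the $L^1$ norm of $R_*'[\sigma_\eta](\xi)$ in either variable is
\[
\prec\eps^2\int_0^{s_1}(1+s)^{-1}\rd s\prec\eps^2 .
\]
Schur's test gives (ii).
\end{proof}

\section{Nonlinear stability and convergence}\label{s:5}

We show that, with overwhelming probability, each of (a)--(d) still holds at time $t_*$. The estimate \eqref{e:main} comes out of the same argument. All stochastic integrands built from the solution are multiplied by $1_{s\le t_*}$, and uniform bounds on stochastic integrals come from BDG and Lemma \ref{l:max}. We fix $\kappa$ so small that all losses $\eps^{-C\kappa}$ below are at most $\eps^{-\delta_1/4}$.

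\begin{proof}[Proof of Theorem \ref{t:1}]
\textbf{Step 1: smoothness and damped modes.}
By \eqref{e:apr}, $\|V\|_{C^1}\prec\eps$, which improves the first half of (d).

Let $A_0=D\partial^2+\omega_0\partial-1$. In the variation of constants formula for $u$ based on $A_0$, the stochastic convolution has $C^{m_*}$ norm at most $C(K_*)\eps^{1/2}\le1$, with overwhelming probability. We know that $\|u\|_\infty\le\|\us\|_\infty+\delta_\star$, and that $\re^{sA_0}$ maps $C^j$ to $C^{j+1}$ with norm $C(1+s^{-1/2})\re^{-s}$. Induction on $j$ then bounds $\|u\|_{C^{m_*}}$ by a constant $K_0$ that does not depend on $K_*$. We take $K_*=K_0+1$.

In the equation for $\zs$ in \eqref{e:X}, the semigroup decays exponentially. The initial value and the nonlinearity are $\prec\eps^2$, and $\cR_\eta$ is bounded. Hence $\|\zs\|_\infty\le\eps^{1-\kappa/2}$ with overwhelming probability, which improves (c).

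\medskip\noindent\textbf{Step 2: the H\"older bound.}
Let $\tilde c=c+a_1\eps^2$, $\widetilde P_s=P_s(\cdot+\tilde cs)$ and $\widetilde P^\circ_s=P^\circ_s(\cdot+\tilde cs)$. For $t\le t_*$, equation \eqref{e:Z} gives
\begin{equation}\label{e:mild}
Z(t)=\widetilde P_t*Z(0)+J(t)+I(t),
\end{equation}
where
\begin{align*}
J(t)&=\int_0^t\widetilde P_{t-s}*(r_0+\partial r_1+\partial^2r_2)\,\rd s,\\
I(t,\xi)&=\eps\int_0^t\!\!\int\cS^*\big(Y\widetilde P_{t-s}(\xi-\cdot)\big)(\eta)\,\rd\tB(s,\eta),
\end{align*}
and $\cS^*\varphi(\eta)=\langle\cS_\eta,\varphi\rangle$. Lemma \ref{l:lin}(ii) and Proposition \ref{p:nf}(i) give, with overwhelming probability,
\begin{align*}
\|J\|_\infty&\prec\eps^{-4}\eps^{4+\delta_1}+\eps^{-2}\eps^{2+\delta_1}+\eps^{1+\delta_1}+\eps^{3/2}\prec\eps^{\delta_1},\\
\|J(\cdot+r)-J\|_\infty&\prec r\eps^{-2}\eps^{4+\delta_1}+r\eps^{2+\delta_1}+\eps^{1+\delta_1}+\eps^{3/2}\prec\eps^{1+\delta_1}r^{1/2}
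\end{align*}
for $1\le r\le\eps^{-2}$. In each line the four terms come from $r_0$, $r_1$, $r_2$ and the initial interval $t<\eps^{-1/2}$.

The function $Z(0)-\cE(h_0(\eps^2\cdot))$ is $\prec\eps^2$. So the first term of \eqref{e:mild} has increments at most $C\eps r^{1/2}$ in the same range of $r$.

The operator $\cS^*$ is bounded on $L^2$, and $Y\le\eps^{-\kappa/10}$. By Lemma \ref{l:lin}(iii), the quadratic variation of $I(t,\xi+r)-I(t,\xi)$ is at most $C\eps^{2-\kappa/5}r$. Hence these increments are at most $C\eps^{1-\kappa/5}r^{1/2}$, with overwhelming probability.

Finally $Z-\cE(h)\prec\eps^2$ and $\cE'(h)\ge\eps^{\kappa/10}$. We conclude that
\[
\|\phi(\cdot+r)-\phi\|_\infty\le\eps^{1-\kappa/2}r^{1/2}\qquad\text{for }1\le r\le\eps^{-2}.
\]
For $r>\eps^{-2}$ the same bound follows from (a). This improves (b).

\medskip\noindent\textbf{Step 3: comparison with the stochastic heat equation.}
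Let $\Av$ denote averaging over the cells $[2\pi j,2\pi(j+1))$, and let $B'$ be an independent cylindrical Wiener process on the ring. If $q>0$, define $B^\sharp$ by
\[
\int\varphi\,\rd B^\sharp=-q^{-1/2}\int\gamma\,\Av\varphi\;\rd\tB+\int(\varphi-\Av\varphi)\,\rd B' .
\]
Since $\Av|\gamma|^2=q$, this is a cylindrical Wiener process. If $q=0$, take $B^\sharp=B'$.

The kernel $\Phi\cR^0_\eta(\xi)$ decays rapidly in $\xi-\eta$, and $\int\Phi\cR^0_\eta(\xi)\,\rd\xi=-\gamma(\eta)$. Also, $Y(\cdot+a)-Y\prec\eps|a|$. With Proposition \ref{p:nf}(ii), we obtain for $\varphi\in L^2$
\[
\|\cS^*(Y\varphi)+\gamma Y\varphi\|_2+\|Y\varphi-\Av(Y\varphi)\|_2\prec\eps\|\varphi\|_2+\int\langle a\rangle^{-4}\|\varphi(\cdot+a)-\varphi\|_2\,\rd a .
\]
Take $\varphi=\widetilde P_{t-s}(\xi-\cdot)$. By Lemma \ref{l:lin}(iii), the square of the right-hand side has a bounded integral over $s\le T\eps^{-4}$. The same lemma allows us to replace $\widetilde P$ by $\widetilde P^\circ$. We may also replace $Y$ by $1+\lambda Z$, since the difference is $\prec\eps^2$. Therefore
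\[
I(t,\xi)-\eps\sqrt q\int_0^t\!\!\int\widetilde P^\circ_{t-s}(\xi-\eta)\,1_{s\le t_*}(1+\lambda Z)\,\rd B^\sharp(s,\eta)
\]
is a stochastic integral with quadratic variation $\prec\eps^2$.

Let $Z^\sharp=\cE(h^\sharp)$ solve
\[
\rd Z^\sharp=(\tilde c\,\partial+d\,\partial^2)Z^\sharp\,\rd t+\eps\sqrt q\,(1+\lambda Z^\sharp)\,\rd B^\sharp,\qquad Z^\sharp(0)=\cE(h_0(\eps^2\cdot)).
\]
By the scaling and translation invariance of white noise,
\[
h^\sharp(t,\xi)=H\big(\eps^4t,\eps^2(\xi+\tilde ct)\big)
\]
for a solution $H$ of \eqref{e:kpz}. The symbols of $\Lambda-c\partial$ and $d\partial^2$ differ by $O(p^3)$, so $(\widetilde P_t-\widetilde P^\circ_t)*Z^\sharp(0)=O(t\eps^6)=O(\eps^2)$.

Put $\Delta=1_{t\le t_*}(Z-Z^\sharp)$. For $t\le t_*$ we have shown that
\begin{equation}\label{e:Delta}
\Delta(t,\xi)=\eps\lambda\sqrt q\int_0^t\!\!\int\widetilde P^\circ_{t-s}(\xi-\eta)\,\Delta(s,\eta)\,\rd B^\sharp(s,\eta)+\mathrm{Err}(t,\xi),
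\end{equation}
where $\sup_{t\le t_*}\|\mathrm{Err}\|_\infty\le C\eps^{3\delta_1/4}$ with overwhelming probability. On the exceptional event, $J$ is still bounded by a power of $1/\eps$. So $1_{t\le t_*}\mathrm{Err}(t,\xi)$ obeys the same bound in every $L^j(\PP)$.

Let $n_j(t)=\sup_\xi\|\Delta(t,\xi)\|_{L^j(\PP)}$ for $j\geq2$. By BDG and Lemma \ref{l:lin}(iii),
\[
n_j(t)^2\le C_j\eps^{3\delta_1/2}+C_j\eps^2\int_0^t(t-s)^{-1/2}n_j(s)^2\,\rd s .
\]
In the variable $\tau=\eps^4t\le T$, the second term does not involve $\eps$. The singular Gronwall lemma gives $n_j\le C_j\eps^{3\delta_1/4}$. Applying Lemma \ref{l:max} to the integral in \eqref{e:Delta}, we find $\sup|\Delta|\le\eps^{\delta_1/2}$ with overwhelming probability.

By Lemma \ref{l:kpz}, $\sup|h^\sharp|\le K/2$ with overwhelming probability. Since $\cE'\ge\eps^{\kappa/10}$ on $[-K,K]$, we obtain
\begin{equation}\label{e:hh}
\sup_{t\le t_*}\|h-h^\sharp\|_\infty\le\eps^{\delta_1/4}.
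\end{equation}
This improves (a).

\medskip\noindent\textbf{Step 4: conclusion.}
By Steps 1--3 and continuity, $t_*=T\eps^{-4}$ with overwhelming probability. Put $\omega_\eps=\omega_0+C_\eps$. In the original frame we have $u(t,x)=\us(\xi)+v(t,\xi)$ at $x=\omega_0t+\xi+\psi(t,\xi)$. The quantities $v$, $\psi-\phi$ and $\partial h$ are $\prec\eps$, and $|h|\le K$. Hence
\[
u(t,x)-\us\big(x-\omega_\eps t-h(t,x-\omega_\eps t)\big)\prec\eps .
\]
Now use \eqref{e:hh}, and set $c_\eps=\omega_\eps-\tilde c$. By Lemma \ref{l:nu}, $c_\eps=\omega'(1)+O(\eps^2)$. The left-hand side of \eqref{e:main} is then $O(\eps^{\delta_1/4})$, so the theorem holds with $\delta=\delta_1/5$.
\end{proof}

\section{Appendix}

\subsection{Uniform bounds on random fields}

\begin{lemma}\label{l:max}
Let $I$ be a continuous random field on a box of fixed dimension and of side at most $\eps^{-C}$. Let $\varsigma\ge\eps^C$. Suppose that, for all $j$ and all $|\pi-\pi'|\le1$,
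\[
\|I(\pi)\|_{L^j(\PP)}\le C_j\varsigma,\qquad\|I(\pi)-I(\pi')\|_{L^j(\PP)}\le C_j\eps^{-C}|\pi-\pi'|^{1/16}.
\]
Then, for every $\beta>0$, we have $\sup|I|\le\eps^{-\beta}\varsigma$ with overwhelming probability.
\end{lemma}

\begin{proof}
By Kolmogorov's criterion and a union bound, the H\"older seminorm of $I$ with exponent $1/32$ is at most $\eps^{-C-1}$ on every unit cube, with overwhelming probability. It therefore suffices to bound $I$ on a grid whose mesh is a fixed power of $\eps$. This follows from Chebyshev's inequality with $j$ large.
\end{proof}

The stochastic integrals in the text depend on their parameters only through the limits of integration, the semigroup kernels, $\Pi_\ell$ and $Q_s$. The second hypothesis thus follows from BDG and the regularity of these kernels.

\subsection{Bounds on the KPZ solution}

\begin{lemma}\label{l:kpz}
In the setting of Theorem \ref{t:1}, let $H$ solve \eqref{e:kpz}. For every $\beta>0$, we have $\sup_{\tau\le T,\,y}|H|\le\beta\log(1/\eps)$ with overwhelming probability.
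\end{lemma}

\begin{proof}
If $\lambda=0$, then $H$ is Gaussian with bounded mean and variance, and we apply Lemma \ref{l:max} to $\re^{\pm H}$.

Let $\lambda\ne0$. Then $\mathsf Y=\re^{\lambda H}$ solves $\partial_\tau\mathsf Y=d\,\partial_{yy}\mathsf Y+\lambda\sqrt q\,\mathsf Y\dot{\mathsf B}$. By BDG and Gronwall's lemma, its moments and the moments of its H\"older increments are bounded, uniformly over rings of length at least $2\pi$. If its negative moments are also bounded, then Lemma \ref{l:max} applies to $\mathsf Y^{\pm1}$ and gives the claim.

We use two comparison principles: $\mathsf Y$ is monotone in its initial value, and it dominates the solution with Dirichlet conditions on any subinterval. Both follow from the Feynman--Kac formula for mollified noise by passing to the limit. By the first, we may assume that $\mathsf Y(0)=1$. Conditioned on the noise after time $T-\tau$, the mean of $\mathsf Y(T,y)$ then has the law of $\mathsf Y(\tau,y)$. Jensen's inequality gives $\EE\,\mathsf Y(\tau,y)^{-j}\le\EE\,\mathsf Y(T,y)^{-j}$.

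By the second principle, $\mathsf Y(T,y)$ dominates the Dirichlet solution on the unit interval centered at $y$, started from a fixed bump function. The law of this solution does not depend on the ring or on $y$. Mueller and Nualart \cite[Thm.~2]{mn} proved that such a Dirichlet solution, with continuous, nonnegative and nonzero initial value, has finite negative moments of all orders at each positive time and each interior point.
\end{proof}

\subsection{From rings to the line}

\begin{proof}[Proof of Theorem \ref{t:2}]
Let $N=\lceil\eps^{-M-1}\rceil$, and identify the ring with $[-\pi N,\pi N]$. We drive it by the restriction of $B$. We cut off $h_0(\eps^2x)$ smoothly in $3N\le|x|\le\pi N$. Let $\tilde u$ be the solution on the ring, and let $\widetilde H$ be given by Theorem \ref{t:1}. On $|x|\le2N$, the functions $u$ and $\tilde u$ have the same initial value and the same noise $W$.

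Since $f$ and $g$ are Lipschitz, the $L^j(\PP)$ norms of $u$ and $\tilde u$, and of their H\"older quotients with exponent $1/8$, are at most $C\re^{Ct}$. Subtract the two variation of constants formulas and estimate the difference with the weight $\re^{-(|x|-N)_+}$. The region $|x|\ge2N$ contributes at most $C\re^{Ct-N}$. BDG and Gronwall's lemma therefore give
\[
\|u(t,x)-\tilde u(t,x)\|_{L^j(\PP)}\le C\re^{Ct-N}\qquad\text{for }|x|\le N .
\]
Since $t\le T\eps^{-4}\ll N$, the right-hand side is at most $\re^{-N/2}$. Interpolating with the H\"older bound verifies the hypotheses of Lemma \ref{l:max}. Hence $|u-\tilde u|\le\eps$ on this region, with overwhelming probability.

Next, extend the white noise that drives $\widetilde H$ from $|y|\le\pi N\eps^2$ to $\R$ by an independent white noise. Let $H$ be the corresponding solution of \eqref{e:kpz} on $\R$. The same weighted estimate, applied to \eqref{e:she}, gives $|\cE(H)-\cE(\widetilde H)|\le\eps^2$ for $\tau\le T$ and $|y|\le N\eps^2$, with overwhelming probability. By Lemma \ref{l:kpz}, this implies $|H-\widetilde H|\le\eps$ there.

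If $|x|\le\eps^{-M}$ and $t\le T\eps^{-4}$, then $|x-c_\eps t|\le N$. The bound $O(\eps^{\delta_1/4})$ obtained in the proof of Theorem \ref{t:1} thus carries over from $(\tilde u,\widetilde H)$ to $(u,H)$, which gives \eqref{e:main}.
\end{proof}

\end{document}
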